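\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\OPT}{\textsc{Opt}}
\newcommand{\MTF}{\textsc{Mtf}}
\newcommand{\TS}{\textsc{Timestamp}}
\newcommand{\BIT}{\textsc{Bit}}
\newcommand{\COMB}{\textsc{Comb}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{List Update with Constant Advice: Below the Ratio 1.6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the list update problem with a number of advice bits that depends neither on the list nor on the request sequence. Boyar, Kamali, Larsen, and L\'opez-Ortiz obtained the competitive ratio $5/3$ with two bits. We show that a constant number of bits gives a ratio strictly below $1.6$. The same bound holds when the bits are random, so we also improve on \COMB, which has been the best known randomized algorithm since 1995. The algorithm uses only free exchanges, and the bound holds without an additive term in both the full and the partial cost model. The improvement over $1.6$ is an absolute constant, but a very small one. We also give an explicit tradeoff for few bits; three bits, for instance, give the ratio $28/17$.
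\end{abstract}

\section{Introduction}

In the list update problem, $l$ items are stored in a linear list, and requests to them are served one at a time. A request to the item in position $i$ costs $i$ in the \emph{full cost model} and $i-1$ in the \emph{partial cost model}. The requested item may then be moved forward at no charge (a \emph{free exchange}). Any other transposition of adjacent items costs $1$ (a \emph{paid exchange}). An online algorithm is \emph{strictly $c$-competitive} if, on every sequence $\sigma$, it pays at most $c$ times the optimal offline cost $\OPT(\sigma)$. For randomized algorithms, we take the expected cost against an oblivious adversary.

The best deterministic ratio is $2$, attained by Move-To-Front (\MTF)~\cite{ST} and by \TS~\cite{Albers}. Among randomized algorithms, \BIT\ achieves $1.75$~\cite{RWS}. The algorithm \COMB\ of Albers, von Stengel, and Werchner~\cite{ASW}, a mixture of \BIT\ and \TS, achieves $1.6$, and this has remained the best known bound; see~\cite{ALS} for a recent account. The known lower bounds are $1.5$ in the full cost model~\cite{Teia} and slightly more in the partial cost model~\cite{AGS01}. Amb\"uhl, G\"artner, and von Stengel~\cite{AGS13} proved that, in the partial cost model, $1.6$ cannot be beaten by a \emph{projective} algorithm, that is, one in which the order of two items depends only on the requests to those two.

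In the advice model~\cite{BKKKM}, an oracle that knows $\sigma$ supplies the algorithm with some bits. With $b$ bits, the algorithm can thus follow the best of $2^b$ deterministic online algorithms. Boyar, Kamali, Larsen, and L\'opez-Ortiz~\cite{BKLL} showed that two bits give the ratio $5/3$, and observed that \COMB\ yields $1.6$ with $l+1$ bits. Mikkelsen~\cite{Mik} proved that, on a fixed list, sublinear advice and randomization are equally powerful, and that sublinear advice cannot beat $1.5$. Consequently, going below $1.6$ with little advice requires going below \COMB.

\subsection{Contribution}

Our main result, Theorem~\ref{thm:main}, is that the ratio $1.6-\eps_0$ is achievable with $b_0$ bits, for absolute constants $\eps_0>0$ and $b_0$. The bits may be advice bits or random bits. As a simpler first step, Theorem~\ref{thm:few} gives the ratio $8(2^b-1)/(5\cdot2^b-6)$ with $b$ bits. This is below $5/3$ from $b=3$ on, and it tends to $1.6$.

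Our algorithms treat each request either as \MTF\ would or as \TS\ would, in the spirit of the randomized algorithms of Albers~\cite{Albers}. We describe them by keys, following the critical request algorithms of~\cite{AGS13}, and we use the phase partition of~\cite{ASW}. The new point is to correlate the choices made for different items, in a way that depends on the whole history. Correlation changes the expected cost by a quadratic form in the choices. We prove that whenever the sequence has many long alternations between pairs of items, an online algorithm can make this form negative. The proof uses the minimax theorem, the weak regularity lemma of Frieze and Kannan~\cite{FK}, and an extremal argument of the energy increment type.

\section{Eager and lazy requests}\label{sec:cost}

We work in the partial cost model. Adding $|\sigma|$ to the costs of both the algorithm and \OPT\ transfers all our bounds to the full cost model.

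Let the initial list be $[a_1,\dots,a_l]$. We prefix $\sigma$ with the dummy requests $a_la_l\dots a_1a_1$, which cost nothing, and we identify requests with their times. The requests of $\sigma$ are called \emph{real}. For a real request $t$, let $t^-$ be the previous request to the same item. The \emph{gap} of $t$ is the interval $(t^-,t)$, and the \emph{rank} $r(t)$ is the number of distinct items requested in the gap. Put $\Lambda=\sum_t r(t)$.

A \emph{labelling algorithm} keeps the list sorted by decreasing \emph{key}. The initial key of an item is the time of its second dummy request. After serving $t$, the algorithm labels it \emph{eager} or \emph{lazy}, and sets the key of the item to $t$ or $t^-$, respectively. Keys never decrease, so only free exchanges are used. Labelling all requests eager gives \MTF, and labelling all of them lazy gives \TS.

Fix two items and delete the requests to all others. A real request is a \emph{switch} of the pair if the request before it is to the other item. A \emph{phase} is a maximal run $u_1,\dots,u_L$ of consecutive switches. The two requests before $u_1$ are to one item, and we call the later one $u_0$. The phase is \emph{finished} if a request follows $u_L$; that request is necessarily to the item of $u_L$. The phase is \emph{bad} if it is unfinished, or if $L$ is odd and at least $3$.

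The \emph{edges} of the phase are $e_i=(u_{i-1},u_i)$ for $2\le i\le L$, and $e_i$ is \emph{odd} if $i$ is odd. Equivalently, $(a,b)$ is an edge if $a^-<b^-<a<b$ and the item of $a$ is not requested between $a$ and $b$. The \emph{sign} of an edge is $M(e_i)=1$ for $i<L$, while $M(e_L)=-1$ if the phase is finished and $M(e_L)=0$ otherwise.

Taking all phases of all pairs together, let
\[
P=\sum\lceil L/2\rceil,\qquad S=\text{number of odd edges},\qquad B=\text{number of bad phases}.
\]
A phase has $\lceil L/2\rceil-1$ odd edges, so there are $P-S$ phases. A request $t$ is a switch of exactly $r(t)$ pairs. Hence $\Lambda=\sum L\le 2P$, and there are at most $\Lambda$ edges.

The next two lemmas are the analysis of~\cite{ASW}, rearranged to allow dependent labels.

\begin{lemma}\label{lem:opt}
$\OPT(\sigma)\ge P$.
\end{lemma}

\begin{proof}
Attribute each unit of cost to a pair of items: the requested item and one preceding it, or the two items of a paid exchange. Between $u_{i-1}$ and $u_i$, inclusive, the pair is charged at least $1$. Indeed, if nothing is charged at $u_{i-1}$, then its item is ahead, and it stays ahead until $u_i$ unless a paid exchange swaps the pair. Apply this for $i=1,3,5,\dots$ in every phase. For each pair, the resulting time intervals are disjoint.
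\end{proof}

\begin{lemma}\label{lem:cost}
Let $q\in[0,1]$ and $v\in[0,1/2]$. Consider a randomized labelling algorithm with $|\Pr[t\text{ eager}]-q|\le\theta$ for all $t$. For an edge $e=(a,b)$, let $\pi(e)=\Pr[a\text{ eager},\ b\text{ lazy}]$. The expected cost is at most
\[
\max\{2-q,\,1+q+v\}(P-S)+(2-2v)S-vB+\sum_e M(e)\bigl(v-\pi(e)\bigr)+\theta\Lambda .
\]
Moreover, every labelling costs at most $2\Lambda$.
\end{lemma}

\begin{proof}
After two consecutive requests to one item of a pair, that item is ahead. So the pair is charged only at switches and at the request finishing a phase. This gives the last claim.

The switch $u_1$ costs $1$. After it, the other item is still ahead exactly if $u_1$ is lazy. For $i\ge2$ we have $u_{i-1}^-<u_i^-<u_{i-1}<u_i$, so after $u_i$ the other item is ahead exactly if $u_{i-1}$ is eager and $u_i$ is lazy. If the event in question has probability $p$, then the next request has expected cost $1-p$ if it is a switch, and $p$ if it finishes the phase.

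The last two terms of the bound therefore account for replacing each $\pi(e)$ by $v$ and each $\Pr[u_1\text{ eager}]$ by $q$. After this replacement, a phase with $L=1$ costs $2-q$ if finished and $1$ otherwise. A phase with $L\ge2$ costs $1+q+(L-2)(1-v)$, plus $v$ if finished. In every case the cost is at most
\[
\max\{2-q,1+q+v\}+(\lceil L/2\rceil-1)(2-2v),
\]
and it is smaller by at least $v$ if the phase is bad.
\end{proof}

For \COMB\ we have $q=2/5$ and $\pi(e)=v=1/5$, and both leading coefficients equal $8/5$.

\section{An algorithm with three bits of advice}

We first replace the independent bits of \BIT\ by a standard pairwise independent family, assigned greedily.

\begin{theorem}\label{thm:few}
For every $b\ge3$, there is a strictly $\frac{8(2^b-1)}{5\cdot2^b-6}$-competitive algorithm with $b$ bits of advice. In particular, three bits give the ratio $28/17<1.648$.
\end{theorem}

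\begin{proof}
Let $\gamma=1/(2^b-1)$ and $v=1/(5-\gamma)$. Colour each request $t$ with a nonzero vector $c(t)\in\mathbb F_2^b$, choosing a colour that is least frequent among the requests $a$ for which $(a,t)$ is an edge. This can be done online, and at most a $\gamma$ fraction of the edges are monochromatic. For $z\in\mathbb F_2^b$, algorithm $A_z$ labels $t$ eager if and only if $\langle c(t),z\rangle=1$.

Choose each nonzero $z$ with probability $4v/2^b$, and $z=0$ with the remaining probability. Each request is eager with probability $2v$. We have $\pi(e)=0$ on monochromatic edges and $\pi(e)=v$ on all others. There are at most $(P-S)+2S$ edges, so Lemma~\ref{lem:cost} bounds the expected cost by
\[
\bigl(\max\{2-2v,1+3v\}+\gamma v\bigr)(P-S)+(2-2v+2\gamma v)S\le 8vP .
\]
Here we used $1+3v+\gamma v=2-2v+2\gamma v=8v$. The advice names the cheapest $A_z$, and Lemma~\ref{lem:opt} completes the proof.
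\end{proof}

\section{An algorithm with a constant number of bits}\label{sec:main}

In this section we prove the main theorem.

\begin{theorem}\label{thm:main}
There are absolute constants $\eps_0>0$ and $b_0$, and $2^{b_0}$ deterministic online algorithms using only free exchanges, whose average cost on every list and every sequence $\sigma$ is at most $(8/5-\eps_0)\OPT(\sigma)$. Thus $b_0$ advice bits, or $b_0$ random bits, suffice to be strictly $(8/5-\eps_0)$-competitive, in both cost models.
\end{theorem}

With $q=2/5+\eps$ and $v=1/5-2\eps$, the bound of Lemma~\ref{lem:cost} begins with $(8/5-\eps)P+5\eps S-vB$. So it suffices to gain a constant for each odd edge, and we can afford a small loss for each bad phase. We obtain this gain from a game that involves only the next few requests to a set of items.

\subsection{A local game}

\begin{definition}
An \emph{instance} consists of a set $I$ of $n$ items, a subset of \emph{available} items, a relation $\to$ on $I$, and times $x_0<x_1<x_2<x_3$ for each $x\in I$. All times are distinct, $x_0<y_1$ for all $x,y$, and $x\to y$ implies $x_0<y_0$. The \emph{requests} of the instance are $x_1$ and $x_2$ for available $x$. For requests with
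\[
x_{i-1}<y_{j-1}<x_i<y_j<x_{i+1},
\]
put $M(x_i,y_j)=M(y_j,x_i)=1$ if $x_{i+1}<y_{j+1}$, and $-1$ otherwise. For all other pairs of requests, $M=0$.
\end{definition}

Consider the pairs $(x,y)$ of available items with $x_0<y_0$ and $x_1<y_1<x_2$. Let $Z$ be the number of them with $x\to y$. Such a pair may show one of the patterns
\[
\text{(D1) } y_2<x_2,\qquad \text{(D2) } x_2<y_2<y_3<x_3,\qquad \text{(D3) } x_3<y_2 .
\]
It is \emph{defective} if $x\to y$ and it shows (D1) or (D2), or if $x\not\to y$ and it shows (D3). Let $D$ be the number of defective pairs.

A \emph{rule} $f$ is a deterministic online procedure, defined on all instances. It is initially given $I$, the relation $\to$, and the order of the times $x_0$. It then sees the other times in chronological order, and learns at $x_1$ whether $x$ is available. When a request $a$ of the instance arrives, the rule outputs $f(a)\in[-1,1]$. Its value is
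\[
F(f)=\sum_{\{a,b\}}M(a,b)f(a)f(b).
\]

\begin{lemma}\label{lem:local}
For every $\delta>0$, there are $c\in(0,1]$ and a probability distribution on finitely many rules such that, on every instance,
\[
\E\,F(f)\le -c\,(Z-\delta n^2)+D .
\]
\end{lemma}

We prove this lemma in Section~\ref{sec:local}. First we derive the theorem from it.

\subsection{Covering the sequence by instances}

Let $R=2^{10}$. A \emph{scale} $m$ is a power of two, possibly $1$. A real request is \emph{$m$-heavy} if its rank is at least $m$. Place an \emph{$m$-mark} immediately after every $m$th $m$-heavy request, and let $g_m$ be the number of $m$-marks. Then
\begin{equation}\label{eq:marks}
\sum_m g_m m^2\le\sum_t\sum_{m\le r(t)}m\le2\Lambda .
\end{equation}
A real request is \emph{$(m,T)$-short} if its rank is at most $Tm$ and its gap contains at most $T^2$ $m$-marks.

At most $s+1$ requests of rank at most $s$ have a gap containing a given time. Indeed, they are requests to distinct items, and all but the last lie in the gap of the last. This has two consequences.
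\begin{itemize}
\item[(a)] A request $t$ is joined by edges to at most $2s+2$ requests of rank at most $s$, since the gap of each neighbour contains $t^-$ or $t$.
\item[(b)] At most $(Tm+1)g_m/T^2\le 2mg_m/T$ requests have rank at most $Tm$ without being $(m,T)$-short.
\end{itemize}

For the analysis only, continue $\sigma$ with three \emph{virtual} passes over the list. Phases, edges, marks, and the numbers $P,S,B,\Lambda$ still refer to $\sigma$ alone. Each $m$-mark $G$ defines an instance as follows.
\begin{itemize}
\item The set $I$ consists of the $\min\{l,Rm+1\}$ most recently requested items.
\item The time $x_0$ is the last request to $x$ before $G$, and $x_1,x_2,x_3$ are the next three.
\item We put $x\to y$ if $x_0<y_0$ and $y_0$ is a switch $u_i$ of this pair with $i$ odd.
\item The item $x$ is available if $x_1$ is real, $m$-heavy, and $(m,R)$-short.
\end{itemize}
A rule can be run online on this instance. Any item whose next request has rank at most $Rm$ belongs to $I$. A given request can be $x_1$, for an available $x$, at no more than $1+\log_2R\le R$ scales and at no more than $R^2$ marks of each. So it plays this role for at most $R^3$ marks, and it is a request of at most $2R^3$ instances.

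\begin{lemma}\label{lem:cover}
Summing over all marks $G$,
\[
\sum n_G^2\le8R^2\Lambda,\qquad \sum D_G\le3R^3B,\qquad \sum Z_G\ge S-40\Lambda/R .
\]
\end{lemma}

\begin{proof}
The first bound follows from $n_G\le2Rm$ and~\eqref{eq:marks}.

For a defective pair, $y_1$ is a real switch. By the definition of $\to$, its phase in the continued sequence has odd length at least $3$, and $y_1$ is one of its last three switches. In $\sigma$ this phase is either the same or cut short, so it is bad, and $y_1$ is still among its last three switches. This gives the second bound.

Let $(a,b)$ be an odd edge. Then $b^-$ is a switch with odd index, and in particular $r(b^-)\ge1$. Let $\Delta\ge1$ be the number of distinct items requested in $[b^-,a)$. Both $r(a)$ and $r(b)$ are at least $\Delta$. Assign the edge to the scale $m$ with $2m\le\Delta<4m$, or to $m=1$ if $\Delta=1$.

The interval $[b^-,a)$ contains at least $m$ $m$-heavy requests. For $\Delta=1$, take $b^-$. Otherwise, take the first requests to the $(m+1)$st, \dots, $(2m)$th distinct items of the interval. Hence there is an $m$-mark $G$ between $b^-$ and $a$. If both endpoints are $(m,R)$-short, then $a=x_1$ and $b=y_1$ for available items with $x\to y$, and the edge is counted by $Z_G$.

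It remains to count the edges with an endpoint $t$ that is not short. Edges with the same first endpoint have distinct values of $\Delta$, and so do edges with the same second endpoint. If $r(t)>Rm$, then $\Delta<4r(t)/R$, which accounts for at most $8\Lambda/R$ edges in total. Otherwise $t$ is one of the requests in~(b), and it lies on at most $8m$ edges assigned to $m$. By~\eqref{eq:marks}, this accounts for at most $32\Lambda/R$ edges.
\end{proof}

Let $T\ge R$ be a constant chosen later. For a rule $f$ and an $m$-mark $G$, let $f_G(t)$ be the output of $f$ if $t$ is a real, $(m,T)$-short request of the instance of $G$. Let $f_G(t)=0$ otherwise. Write $F_G$ for the value on that instance.

\begin{lemma}\label{lem:truncate}
For every rule $f$,
\[
\sum_G\ \sum_{e=(a,b)}M(e)f_G(a)f_G(b)\le\sum_GF_G(f)+6R^3B+20R^4\Lambda/T .
\]
\end{lemma}

\begin{proof}
The left side is obtained from $\sum_GF_G(f)$ by deleting terms, each of absolute value at most $1$. There are two kinds of deleted terms.

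The first kind involves a virtual request, or an edge whose sign in $\sigma$ is $0$. In either case, the last real request of the pair of items is a switch and is a request of the instance. So the pair has an unfinished phase. Each such phase is concerned at no more than $2R^3$ marks, with at most three nonzero terms at each.

The second kind involves a real request $t=x_2$ that is not $(m,T)$-short. It occurs in at most $2n_G\le4Rm$ terms of the instance. If $r(t)>Tm$, this is at most $4Rr(t)/T$, for a total of at most $4R^4\Lambda/T$. By~(b), the remaining cases contribute at most $\sum_m(2mg_m/T)\cdot R^2\cdot4Rm\le16R^3\Lambda/T$.
\end{proof}

Each instance will be given a random sign. To use only constantly many signs, let $h>4T^2$ be an integer, and give the $i$th mark of scale $2^k$ the colour $\chi=(k\bmod h,\ i\bmod h)$. An edge $(a,b)$ \emph{clashes} if $f_G(a)f_{G'}(b)\ne0$ for some rule $f$ and two distinct marks $G,G'$ of the same colour.

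\begin{lemma}\label{lem:clash}
At most $32RT\Lambda/2^h$ edges clash.
\end{lemma}

\begin{proof}
Suppose $G$ and $G'$ have the same scale $m$. Then $G$ lies in the gap of $a$, or $a^-$ is short and $G$ lies in its gap. The same holds for $G'$ and $b$. The gaps of $a$ and $b$ overlap, so both marks lie in an interval containing at most $4T^2<h$ $m$-marks. Their colours therefore differ.

Thus the scales differ by a factor of at least $2^h$. Let $m$ be the larger one. The edge joins one of the at most $4Rm$ requests of that instance to a request of rank at most $s=Tm/2^h$, where $s\ge1$. By~(a) and~\eqref{eq:marks}, there are at most $\sum_m g_m\cdot4Rm\cdot4Tm/2^h\le32RT\Lambda/2^h$ such edges.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:local} with $\delta=1/(8R^3)$ to obtain $c$ and a distribution on rules. Let $\lambda=1/(2R^3)$, and define $\eps>0$, $q$, and $v$ by
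\[
q=\tfrac25+\eps,\qquad v=\tfrac15-2\eps,\qquad 5\eps=v\lambda^2c .
\]
Choose $T$, and then $h>4T^2$, so large that with $p=h^2$,
\[
\zeta:=20R^4/T+64RT/2^h+5/p\le\eps/50 .
\]

With probability $5\eps$ we run \MTF, and with probability $1/5+3\eps$ we run \TS. With the remaining probability $4v$, we draw the following independently at the start:
\begin{itemize}
\item one rule $f$ from the distribution;
\item a uniform sign $z_\chi\in\{-1,1\}$ for each of the $p$ colours of marks;
\item uniform numbers $Y_1,\dots,Y_p\in\{1,\dots,p\}$.
\end{itemize}
Give each request $t$ a colour $j(t)\in\{1,\dots,p\}$ greedily, as in the proof of Theorem~\ref{thm:few}, so that at most $\Lambda/p$ edges are monochromatic. Put
\[
\mu_t=\lambda\sum_G z_{\chi(G)}f_G(t)\in[-1,1],
\]
and label $t$ eager if and only if $Y_{j(t)}\le p(1+\mu_t)/2$.

Given $f$ and the signs, $t$ is eager with probability within $1/p$ of $(1+\mu_t)/2$. Since $\E\mu_t=0$, the whole algorithm labels $t$ eager with probability within $1/p$ of $5\eps+2v=q$.

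Neither \MTF\ nor \TS\ contributes to $\pi(e)$. If $e=(a,b)$ is not monochromatic, then the two labels are independent given $f$ and the signs. Hence $v-\pi(e)$ is within $2/p$ of $v\,\E[\mu_a\mu_b]$. If $e$ also does not clash, then
\[
\E[\mu_a\mu_b]=\lambda^2\,\E\sum_Gf_G(a)f_G(b).
\]
For a monochromatic or clashing edge, $v-\pi(e)$ differs from $v$ times the right side by at most $2$. Lemmas~\ref{lem:cost} and~\ref{lem:local}--\ref{lem:clash} now bound the expected cost by
\[
(\tfrac85-\eps)P+5\eps S-vB+v\lambda^2\bigl(-c(S-41\Lambda/R)+9R^3B\bigr)+\zeta\Lambda .
\]
The terms in $S$ cancel, and $9R^3\lambda^2\le1$. As $\Lambda\le2P$, the expected cost is at most
\[
\bigl(\tfrac85-\eps+410\eps/R+2\zeta\bigr)P\le(\tfrac85-0.55\eps)P .
\]

The algorithm is a fixed distribution on a fixed finite family of deterministic labelling algorithms. Each of them costs at most $4P$. Rounding the probabilities to multiples of $2^{-b_0}$, for a large constant $b_0$, therefore adds at most $0.05\eps P$. By Lemma~\ref{lem:opt}, the theorem holds with $\eps_0=\eps/2$.
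\end{proof}

\section{Analysis of the local game}\label{sec:local}

We now prove Lemma~\ref{lem:local}. If it fails, then there are random instances with many pairs counted by $Z$ and almost no defects, on which $F$ is essentially positive semidefinite. We will find a set of requests whose parts all look alike to this form. This is impossible, because the early and the late parts interact differently with the next requests to the items in the middle.

\subsection{Classes and chunks}

We use the weak regularity lemma in the following form.

\begin{lemma}[\cite{FK}]\label{lem:fk}
For every $k$ there is $K_k$ with the following property. For every relation $\to$ on a set $I$ of size $n$, there are a partition of $I$ into at most $K_k$ classes and a function $\rho:I\times I\to[0,1]$, constant on each product of two classes, such that
\[
\Bigl|\sum_{x\in X,\,y\in Y}\bigl([x\to y]-\rho(x,y)\bigr)\Bigr|\le n^2/k\qquad\text{for all }X,Y\subseteq I .
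\]
\end{lemma}

Fix such a partition, with numbered classes, as a function of $k$ and the initial data of the instance. Cut $I$, ordered by the times $x_0$, into $k$ \emph{intervals} of size at most $\lceil n/k\rceil$. After refining the partition and enlarging $K_k$, each class lies in one interval. Write $C\prec C'$ if the interval of $C$ comes before that of $C'$.

\begin{lemma}\label{lem:transfer}
There is a sequence $\gamma_k\to0$ with the following property. Let $n\ge k$, and let $E$ be a set of ordered pairs of distinct available items, where membership depends only on the relative order of their eight times. Then
\[
\Bigl|\sum_{(x,y)\in E}\bigl([x\to y]-\rho(x,y)\bigr)\Bigr|\le\gamma_kn^2 .
\]
\end{lemma}

\begin{proof}
Let $j=\lfloor k^{1/9}\rfloor$. Cut the $4n$ times into $j$ consecutive groups of size at most $5n/j$. At most $20n^2/j$ pairs have two times in a common group. Classify the available items by the groups of their four times. The remaining pairs of $E$ form at most $j^8$ disjoint products $X\times Y$, so $\gamma_k=21/j$ suffices.
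\end{proof}

Call a pair of classes $C\prec C'$ \emph{odd} if $\rho\ge1/2$ on $C\times C'$, and \emph{even} otherwise. A pair of available items is \emph{exceptional} if its classes are odd and it shows (D1) or (D2), or if its classes are even and it shows (D3). Lemma~\ref{lem:transfer}, applied to these two sets of patterns, shows that
\begin{equation}\label{eq:exc}
\text{there are at most } 2D+4\gamma_kn^2\text{ exceptional pairs.}
\end{equation}

A \emph{selection} is a set $U$ of available items, chosen online at the times $x_1$, together with a \emph{capacity} $s\ge|U|$. Its \emph{vector} $u$ takes the value $n/s$ on $x_1$ for $x\in U$, and is zero elsewhere. (Put $u=0$ if $s=0$.) We consider only selections generated in finitely many steps as follows.
\begin{itemize}
\item For any $k$, the available items of a class form a selection of capacity $n$.
\item Given a selection $(U,s)$ and integers $k,N$, let $s'=\lfloor s/N\rfloor$. Within each class, split the members of $U$, in order of arrival, into consecutive \emph{chunks} of $s'$ items; the last may be smaller. Number all chunks $U_1,U_2,\dots$ in the order in which they start, and let any further $U_j$ be empty. Each $U_j$ is a selection of capacity $s'$.
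\end{itemize}
A chunk is \emph{full} once it has $s'$ members. At any time, at most $K_k$ chunks have started without being full. For each selection, $s/n$ tends to a positive constant as $n\to\infty$.

We also use \emph{gated} vectors. These give the value $\gamma n/s$ to $x_1$ for $x\in U$, or to $x_2$ for $x\in U$, where the \emph{gate} $\gamma\in[0,1]$ is computed when that request arrives. Each gate used below is an explicit function of the instance, specified by a selection and finitely many integers. Thus all the vectors used in this section form a countable family, defined independently of any distribution on instances. Let $\mathcal F$ be its rational linear span. The members of $\mathcal F$ are computable online and uniformly bounded on all instances, each by its own constant. Enumerate those with values in $[-1,1]$ as rules $f_1=0,f_2,f_3,\dots$.

\subsection{Proof of Lemma~\ref{lem:local}}

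It suffices to find $\nu\ge2$ and a distribution on $f_1,\dots,f_\nu$ such that
\begin{equation}\label{eq:goal}
\E F(f)\le-(Z-\delta n^2)/\nu^2+D
\end{equation}
on all instances with $n\ge\nu$. Indeed, for $n<\nu$ choose $i,j\in\{1,\dots,\nu\}$ uniformly, and let $x,y$ be the $i$th and $j$th items in the order of the times $x_0$. If they exist and $x\to y$, output $1$ at $x_1$ and $-1$ at $y_1$, whenever these are requests of the instance. Output $0$ elsewhere. This gives $\E F\le-(Z-2D)/\nu^2$, which implies~\eqref{eq:goal}.

Suppose that there is no such $\nu$. By compactness and the minimax theorem, for each $\nu$ there is a finitely supported distribution on instances with $n\ge\nu$ such that
\[
\E\Bigl[\frac{F(f_j)-D}{n^2}+\frac{Z/n^2-\delta}{\nu^2}\Bigr]>0\qquad\text{for all }j\le\nu .
\]
Since $f_1=0$ and $Z\le n^2$, it follows that
\[
\E[Z/n^2]>\delta,\qquad \E[D/n^2]<\nu^{-2},\qquad \E[F(f_j)/n^2]>-\nu^{-2}\quad(j\le\nu).
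\]
Pass to a subsequence of $\nu$ along which the limit
\[
Q(f,g)=\lim_\nu\E\Bigl[n^{-2}\sum_{a,b}M(a,b)f(a)g(b)\Bigr]
\]
exists for all $f,g\in\mathcal F$; the sum is over ordered pairs. Then $Q$ is a positive semidefinite symmetric bilinear form, so it satisfies the Cauchy--Schwarz inequality. Write $Q(f)=Q(f,f)$. Vectors of selections and gated vectors have $\ell_1$-norm at most $n$, so $|Q|\le1$ on pairs of them. Let $d\le 1$ be the supremum of $Q(u)$ over the vectors $u$ of all selections.

\paragraph{Step 1: $d>0$.}
The sum of $M(x_1,y_1)$ over available pairs with $x\to y$ is at least $Z-2D$. Apply Lemma~\ref{lem:transfer} to the pairs with $x_0<y_0$ and $M(x_1,y_1)=1$, and to those with $x_0<y_0$ and $M(x_1,y_1)=-1$. Then discard the at most $n\lceil n/k\rceil$ pairs lying in one interval. Let $w_i$ be the vector of the $i$th class $C_i$. For large $k$ we obtain
\[
\sum_{i,j}Q\bigl([C_i\prec C_j]\,\rho(C_i,C_j)\,w_i,\ w_j\bigr)>0 .
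\]
By Cauchy--Schwarz, $Q(w_j)>0$ for some $j$.

\paragraph{Step 2: the chunks of a nearly extremal selection look alike.}
Let $\eta>0$ be sufficiently small in terms of $d$. Fix a selection $(U,s)$ whose vector has $Q(u)>d-\eta$. Next choose $k$ sufficiently large in terms of $\eta$ and $\lim s/n$, and then $N\ge K_k/\eta$. Put $N'=N+K_k$. For large $n$, all nonempty chunks are among $U_1,\dots,U_{N'}$. Let $u_j$ be their vectors. The average of the $u_j$ is $(N/N')u$, up to $o(n)$ in $\ell_1$-norm. Since $Q(u_j)\le d$,
\begin{equation}\label{eq:alike}
\avg_jQ(u_j-u)\le d-2(N/N')Q(u)+Q(u)\le3\eta .
\end{equation}

A \emph{sample} $(j,y)$ consists of a uniform index $j\le N'$ and an item $y$, which equals each member of $U_j$ with probability $1/s'$ and is void otherwise. Void items contribute zero to all expressions and satisfy no conditions. Samples are independent given the instance. From now on, probabilities are over both the instance and the samples, with $\nu$ large. We write $\approx$ for equality up to $O(\eta^{1/4})$ as $\nu\to\infty$, with an absolute implied constant.

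Let $(i,x)$, $(i',x')$, and $(j,y)$ be samples. A gate may depend on the indices of all samples, but not on the other sampled items. We claim that
\begin{align}
\E[\gamma\,M(x_1,y_1)]&\approx\E[\gamma\,M(x'_1,y_1)]&&\text{for every gate $\gamma$ at $y_1$},\label{eq:C}\\
\E[\gamma\,M(x_2,y_1)]&\approx0&&\text{for every gate $\gamma$ at $x_2$}.\label{eq:F}
\end{align}
Let $g$ denote the gated vector. In the limit, the two sides of~\eqref{eq:C} are the averages of $Q(g,u_i)$ and $Q(g,u_{i'})$ over the indices. By~\eqref{eq:alike} and Cauchy--Schwarz, both are within $\sqrt{3\eta}$ of the average of $Q(g,u)$.

In the same way, \eqref{eq:F} follows if the average of $Q(g,u)$ is $\approx0$. Let $\theta=\eta^{1/4}$. The indices $i\le\theta N'$ contribute at most $\theta$. Fix $i>\theta N'$ and consider the indices $e\le\theta N'$. For $z\in U_e$, a nonzero $M(x_2,z_1)$ requires $x_1<z_1$. This is possible only if $U_e$ was not full when $U_i$ started, which holds for at most $K_k$ indices $e$ in each instance. So the average of $Q(g,u_e)$ over these $e$ is $O(\eta/\theta)$. By~\eqref{eq:alike}, that average differs from $Q(g,u)$ by $O(\sqrt\eta/\theta)$. This proves~\eqref{eq:F}.

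Outside an event of probability $O(\eta)$, two nonvoid samples $(i,x)$ and $(j,y)$ with $i<j$ have the following properties:
\begin{itemize}
\item $U_i$ is full before $U_j$ starts, and $U_j$ eventually becomes full;
\item $x_2$ is not between the first and the last arrival of $U_j$;
\item $x$ and $y$ lie in different intervals, and $(x,y)$ is not exceptional.
\end{itemize}
The first two hold because at most $K_k\le\eta N'$ chunks have started without being full at any time. The third follows from~\eqref{eq:exc} and the choice of $k$, since each item is sampled with probability at most $2/s$. We use these properties freely and absorb their failure into $\approx$. Call $(i,j)$ \emph{odd} or \emph{even} if $i<j$, both chunks are nonempty, and their classes form an odd or even pair, respectively.

\paragraph{Step 3: many pairs of chunks are odd.}
Use~\eqref{eq:F} with the gate that is $1$ if $(i,j)$ is even and $U_j$ has started before $x_2$, and $0$ otherwise. On even pairs (D3) is excluded. So $M(x_2,y_1)$ is the indicator of $x_1<y_1<x_2<y_2$, and
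\begin{equation}\label{eq:even}
\Pr[(i,j)\text{ even},\ x_1<y_1<x_2<y_2]\approx0 .
\end{equation}
On the other hand, $\E M(x_1,y_1)\approx d$, so by symmetry $\E[M(x_1,y_1);\,i<j]\approx d/2$. For $i<j$, the value $M(x_1,y_1)=1$ requires that $(i,j)$ be odd or even and that $x_1<y_1<x_2<y_2$. For $y\in U_j$, define
\[
\varphi(i,y)=[(i,j)\text{ odd}]\cdot\frac{|\{x\in U_i:\ x_1<y_1<x_2\}|}{s'} .
\]
This number is known at time $y_1$. By~\eqref{eq:even}, $\E\varphi(i,y)\ge d/3$.

\paragraph{Step 4: $\varphi(i,y)$ hardly depends on $i$.}
Use~\eqref{eq:C} with the gate $\gamma=[\,i'<j\text{ and }\varphi(i,y)>\varphi(i',y)\,]$. When $\gamma=1$, the pair $(i,j)$ is odd, so (D1) is excluded. Hence the left side is $\approx\E[\gamma\varphi(i,y)]$. By~\eqref{eq:even}, the right side is at most $\E[\gamma\varphi(i',y)]+O(\eta^{1/4})$. Therefore
\[
\E\bigl[(\varphi(i,y)-\varphi(i',y))^+;\ i'<j\bigr]\approx0 .
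\]
Call $y$ \emph{active} if $\avg_i\varphi(i,y)\ge d/6$. By Step~3, a sample is active with probability at least $d/6$. If $y$ is active and $\varphi(i',y)<d/12$, then $\avg_i(\varphi(i,y)-\varphi(i',y))^+\ge d/12$. Consequently,
\begin{equation}\label{eq:active}
\Pr[\,y\text{ active},\ i'<j,\ \varphi(i',y)<d/12\,]=O(\eta^{1/4}/d).
\end{equation}

\paragraph{Step 5: three chunks form an odd triangle.}
Take samples $(h,w)$, $(i,x)$, and $(j,y)$. By Jensen's inequality and symmetry, with probability at least $(d/6)^3/6-O(\eta)$ they are all active and $h<i<j$. By~\eqref{eq:active}, the event
\[
h<i<j,\qquad \varphi(h,x),\ \varphi(i,y),\ \varphi(h,y)\ \ge d/12
\]
then has probability at least $d^3/6^4-O(\eta^{1/4}/d)$. This event does not involve $w$. Conditioned on it, $w_1<y_1<w_2$ holds with probability at least $d/12$.

Let $\Gamma$ be the event that $(h,i)$, $(i,j)$, and $(h,j)$ are all odd and that the three chunks are full before $w_2$. We have shown that, for small $\eta$,
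\begin{equation}\label{eq:gamma}
\Pr[\Gamma]\ge d^4/20000 .
\end{equation}
The event $\Gamma$ involves $w$ and the indices, but not $x$ or $y$, and it is decided by time $w_2$.

\paragraph{Step 6: the contradiction.}
On $\Gamma$, we have $w_1<x_1<y_1<w_2$. Excluding (D1) for $(w,x)$ and then for $(x,y)$, and excluding (D2) for $(w,x)$, we get
\[
w_2<x_2<y_2\qquad\text{and}\qquad w_3<x_3 .
\]
So $M(w_2,x_1)$ is $1$ if $x_2<w_3$ and $-1$ otherwise. Likewise, $M(w_2,y_1)$ is $1$ if $y_2<w_3$ and $-1$ otherwise. Put
\[
A_1=\Pr[\Gamma,\ x_2<w_3],\qquad A_2=\Pr[\Gamma,\ y_2<w_3].
\]
Two applications of~\eqref{eq:F}, with the indicator of $\Gamma$ as a gate at $w_2$, give
\[
A_1\approx\tfrac12\Pr[\Gamma]\approx A_2 .
\]

Finally, use the following gate at $x_2$: the number of $w\in U_h$ for which $\Gamma$ holds and $w_2<x_2<w_3$, divided by $s'$. This is known at time $x_2$, and~\eqref{eq:F} gives
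\[
\E[M(x_2,y_1);\ \Gamma,\ x_2<w_3]\approx0 .
\]
But if $\Gamma$ holds and $y_2<w_3$, then $x_2<y_2<w_3<x_3$, so $M(x_2,y_1)=1$. Up to $O(\eta)$, the expectation is therefore at least
\[
A_2-(A_1-A_2)\approx\tfrac12\Pr[\Gamma].
\]
Thus $\Pr[\Gamma]=O(\eta^{1/4})$, which contradicts~\eqref{eq:gamma} for small $\eta$. This proves Lemma~\ref{lem:local}, and with it Theorem~\ref{thm:main}. \qed

\section{Concluding remarks}

Table~\ref{tab} compares our upper bounds with the earlier ones.

The partitions of Lemma~\ref{lem:fk} can be computed deterministically in polynomial time~\cite{DKMRS}, and all other operations of our rules are elementary. Hence the algorithms of Theorem~\ref{thm:main} run in polynomial time, and the oracle can find the advice by simulating them. This also gives a deterministic polynomial-time $(1.6-\eps_0)$-approximation for the offline problem, improving the factor $5/3$ of~\cite{BKLL}.

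We have not determined the optimal ratio. In the full cost model, the best ratio attainable with constant advice, or with randomization, now lies in $[1.5,\,1.6-\eps_0]$, and it remains open whether it is $1.5$. Our proof gives no useful numerical values for $\eps_0$ and $b_0$, since it relies on regularity and compactness. We also do not know whether $5/3$ can be improved with only two bits.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Resource & Ratio & Source\\
\hline
$2$ advice bits & $5/3$ & \cite{BKLL}\\
$l+1$ advice bits & $1.6$ & \cite{ASW,BKLL}\\
Randomization & $1.6$ & \cite{ASW}\\
\hline
$3$ advice bits & $28/17$ & Theorem~\ref{thm:few}\\
$b\ge3$ advice bits & $1.6+O(2^{-b})$ & Theorem~\ref{thm:few}\\
$O(1)$ advice bits or random bits & $1.6-\eps_0$ & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Upper bounds on the competitive ratio, valid in both cost models.}
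\label{tab}
\end{table}

\end{document}
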